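\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Ch}{\mathsf{T}}
\newcommand{\Enc}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}

\title{Decoding at the Holevo capacity in polynomial time:\\ tree tensor networks and polar codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
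Polar codes attain the capacity of channels with classical inputs and quantum outputs, but efficient decoders that preserve this property have been available only for special outputs, such as pure or commuting states. We give a polynomial-time quantum decoder for arbitrary mixed states. It yields codes of rate within $\delta$ of the Holevo capacity for which the block length and the costs of construction, encoding and decoding are polynomial in $1/\delta$.
The decoder rests on a general result on tree tensor networks of bounded rank: the optimal measurement for distinguishing two states in this format can be approximated by a circuit whose size grows only by a constant factor per level of the tree. The proof resembles the multilinear encoding of compositional functions, with operator-valued rather than scalar intermediate variables.
\end{abstract}

\section{Introduction}

A classical-quantum channel assigns a density operator $\sigma_x$ to each letter $x$ of a finite alphabet. By the theorem of Holevo \cite{Holevo} and of Schumacher and Westmoreland \cite{SW}, its capacity is the maximum over input distributions $p$ of
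\begin{equation}\label{eq:chi}
 \chi(p)=S\Bigl(\sum_x p_x\sigma_x\Bigr)-\sum_x p_x S(\sigma_x),
\end{equation}
where $S$ is the von Neumann entropy. To approach this rate, the receiver must in general measure many outputs jointly, and the coding theorem gives no efficient way of doing so. Concatenation \cite{Forney} with an inner code decoded by brute force has polynomial cost at each fixed rate, but this cost is exponential in a power of $1/\delta$, where $\delta$ is the gap to capacity. For classical channels, the polar codes of Ar\i kan \cite{Arikan} reduce all costs to polynomials in $1/\delta$ \cite{GX,HAU}.

Wilde and Guha \cite{WG} showed that polar codes also work for classical-quantum channels. Their decoder determines the bits one after another, each by a measurement that optimally distinguishes two states on all $N$ outputs. They left open whether decoding can be done in time polynomial in $N$. This problem is the subject of \cite{WLH}, where efficient measurements are found for a part of the bits. For pure output states, it was solved through belief propagation with quantum messages, introduced by Renes \cite{Renes} and analyzed further by Piveteau and Renes \cite{PR}. The extension of that method to mixed states \cite{BMP,MBP} is efficient, but its measurements are not optimal and it is not known to attain capacity. General algorithms for the pretty good measurement \cite{GLMQW} depend polynomially on dimensions or condition numbers that are here exponential in $N$. To our knowledge, no decoder of polynomial, or even quasi-polynomial, size was known for general mixed states.

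Our accounting of costs per tree level follows a pattern from approximation theory. For commuting outputs, the decision on one bit is a compositional function: each node of a balanced tree combines two likelihood ratios into one. A result of Bachmayr, Nouy and Schneider \cite{BNS} on such functions reads, in simplified form: \emph{a function of $d$ variables that is composed of bivariate $B$-Lipschitz functions, $B\ge1$, along a tree with $L$ levels can be approximated to accuracy $\eps$ by a tree tensor network whose size is $B^{O(L)}$ times a polynomial in $d$ and $1/\eps$.} In their constructive proof, the range of each intermediate scalar is divided into cells. Expanded in functions attached to these cells, every constituent becomes a multilinear map. Each level then costs only a constant factor, so that the total is polynomial when $L=O(\log d)$.

For noncommuting states there is no scalar likelihood ratio to be discretized. We replace it by an integer-valued observable that roughly estimates the logarithm of the eigenvalues of the states at a node, and we use its eigenspaces as cells. The resulting expansions of operators again combine bilinearly at the nodes. The quality of the cells is measured by one number $t$, which is essentially squared at each node. The main new step is a refinement of the cells that lowers $t$ to $t^{3/5}$, introduces no error, and multiplies the circuit size by a factor depending only on $t$. Its exactness is essential. An approximate step would need an accuracy, and hence a cost factor, depending on $N$, and a product of $\log N$ unbounded factors is not polynomial.

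We obtain two main results. The first is Theorem~\ref{thm:helstrom}: \emph{if two states on $(\mathbb C^n)^{\otimes d}$ are given by normalized tree tensor networks of rank $r$ on a common tree of depth $L$, they can be distinguished with success probability within $\eps$ of the optimum by a circuit of size $(2r)^{O(L)}(n/\eps)^{O(1)}$.} No assumption is made on their eigenvalues. The second follows because the states that occur in polar decoding have this form with $r=2$ and $L=\log N$: \emph{polar codes can be decoded in polynomial time on every classical-quantum channel, and they attain the Holevo capacity with complexity polynomial in $1/\delta$} (Proposition~\ref{prop:decoder} and Theorem~\ref{thm:main}). This also requires a block length polynomial in $1/\delta$. Hirche and Reeb \cite{HR} proved a subexponential bound, and a polynomial one conditionally on a conjecture; we include a short unconditional proof.

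\medskip
Section~\ref{sec:prelim} collects facts on quantum circuits and defines the tensor format. Section~\ref{sec:measure} contains the recursive construction and the result on optimal measurements. Polar codes are treated in Section~\ref{sec:polar}.

\section{Block encodings and tree tensor networks}\label{sec:prelim}

We begin with the operations on circuits that will be used, and then describe the class of operators to which they are applied. All Hilbert spaces are registers of qubits, with matrices padded by zeros where necessary. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms, and $|X|=(X^*X)^{1/2}$. Logarithms are to base two. The letter $C$ and the constants implicit in $O(\cdot)$ are absolute.

\subsection{Circuits and block encodings}

The \emph{size} of a circuit of one- and two-qubit gates is the number of its gates plus the number of its qubits. A circuit $U$ is a \emph{block encoding} of a contraction $X\colon\Kc_1\to\Kc_2$ if
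\[
 X=(\bra0\otimes\one)\,U\,(\ket0\otimes\one),
\]
where the two ancilla registers may differ. The identity is required to hold exactly, with no normalizing factor. A circuit with an output in $\{\pm1\}$ \emph{measures} the Hermitian contraction $M$ if its expected output on each input state $\rho$ is $\tr(M\rho)$. We denote the Chebyshev polynomials by $\Ch_m$.

\begin{lemma}\label{lem:calculus}
Let $X,X_1,\dots,X_q$ have block encodings of size at most $s$.
\begin{enumerate}[{\rm(i)}]
\item The adjoint $X^*$ has a block encoding of size $s$. The product and the tensor product of the $X_i$, and $\sum_i a_iX_i$ with $\sum_i|a_i|\le1$, have block encodings of size $O(q^2s)$.
\item An explicitly given contraction with at most $n$ rows and columns has a block encoding of size $n^{O(1)}$.
\item The operators $\Ch_m(|X|)$ for even $m$, and $X\,(\Ch_m(y)/y)|_{y=|X|}$ for odd $m$, have block encodings of size $O((m+1)s)$.
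\item Let $X$ be Hermitian and $\kappa,\eta\in(0,1)$. A circuit of size polynomial in $s$, $1/\kappa$ and $\log(1/\eta)$ measures $\vartheta(X)$, for a function with $|\vartheta|\le1$ and $\sgn(y)\vartheta(y)\ge1-\eta$ for $\kappa\le|y|\le1$.
\end{enumerate}
\end{lemma}

These facts are standard. For (i) and (iii), see \cite{LC,GSLW}. Item (ii) follows by decomposing a unitary dilation into gates \cite[Section 4.5]{NC}. For (iv), the Hadamard test has acceptance operator $(\one+X)/2$, and one applies to it the amplification procedure of Marriott and Watrous \cite{MW}, which needs only one copy of the input.

All our circuits are assembled by these rules from matrices of polynomial dimension whose entries can be computed to any precision in polynomial time. At the very end, each such building block may be approximated over a finite universal gate set closed under inverses. The errors add, so this costs only a polynomial factor, and the description of the circuit is computed in time polynomial in its size and in the length of the input. We therefore work with exact gates.

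\subsection{Tree-based formats for operators}

Let $T$ be a binary dimension tree over $\{1,\dots,d\}$, $d\ge2$. Its nodes are subsets of $\{1,\dots,d\}$, its root is the full set, its leaves are the singletons, and every other node is the disjoint union of its two children. We denote its depth by $L$, so that $d\le2^L$. For a node $\alpha$, let $\Hc_\alpha=\bigotimes_{\nu\in\alpha}\mathbb C^n$.

A \emph{normalized network of rank $r$} assigns to each node $\alpha$ Hermitian operators $\rho^\alpha_1,\dots,\rho^\alpha_r$ on $\Hc_\alpha$ with $\|\rho_j^\alpha\|_1\le1$, such that for a node $\alpha$ with children $\beta,\beta'$,
\begin{equation}\label{eq:network}
 \rho^\alpha_j=\sum_{a,b=1}^r c^\alpha_{jab}\,\rho^\beta_a\otimes\rho^{\beta'}_b,\qquad c^\alpha_{jab}\in[-1,1].
\end{equation}
It \emph{represents} the first operator at the root. It is specified by the matrices at the leaves and the coefficients $c^\alpha_{jab}$, whose real and imaginary parts we take to be rational. If two states have such networks of rank $r$ on the same tree, half their difference has one of rank $2r$.

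\begin{example}[Product states]\label{ex:product}
A product of $d$ density operators has a normalized network of rank one on a balanced tree, for which $L=\lceil\log d\rceil$.
\end{example}

\begin{example}[Hidden Markov sources]\label{ex:hmm}
Consider a Markov chain with $q$ states that emits at each step a density operator depending on its current state. Take a balanced tree of intervals. To an interval and a pair $(a,a')$, assign the emitted operator summed over the paths from $a$ to $a'$, weighted by their transition probabilities. These operators are positive with trace at most one. The state of $d$ consecutive emissions thus has a normalized network of rank $q^2$.
\end{example}

\section{Measurement of tree tensor networks}\label{sec:measure}

The eigenvalues of an operator in the format \eqref{eq:network} are typically exponentially small in $d$, so that a block encoding of the operator itself is of little use. In this section, we construct a rescaled encoding from the leaves to the root, and then extract from it the sign of the operator.

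\subsection{Graded encodings}

A \emph{grading} of a space $\Kc$ is a Hermitian operator $G=\sum_k kP_k$ with integer eigenvalues and spectral projections $P_k$. An operator $X$ on $\Kc$ is the sum of its components
\[
 X_h=\sum_l P_{l+h}XP_l,\qquad h\in\mathbb Z.
\]
Since $X_h$ is the mean of $e^{-ih\theta}e^{i\theta G}Xe^{-i\theta G}$ over $\theta\in[0,2\pi]$,
\begin{equation}\label{eq:component}
 \sum_l\|P_{l+h}XP_l\|_1=\|X_h\|_1\le\|X\|_1.
\end{equation}
We set $w_h=1+|h|$ and note that $\sum_h w_h^{-2}=\pi^2/3-1<4$.

Let $\rho_1,\dots,\rho_r$ be Hermitian operators on $\Hc$ with $\|\rho_j\|_1\le1$. A \emph{graded encoding} of this tuple consists of an isometry $J\colon\Hc\to\Kc$, a grading $G$ of $\Kc$, and block encodings of the three operators
\begin{equation}\label{eq:E}
 J,\qquad \Gamma=\sum_k\ket k\otimes P_k,\qquad
 E=\sum_{j=1}^r\sum_h w_h\,\ket j\ket h\otimes(\tilde\rho_j)_h\,2^{-G},
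\end{equation}
where $\tilde\rho_j=J\rho_jJ^*$. In particular, $\|E\|\le1$. The \emph{weight} of the encoding is
\[
 \tr(J^*2^GJ).
\]
The condition $\|E\|\le1$ says that $2^G$ dominates the operators $\tilde\rho_j$, and a small weight says that it does so without much waste. If the weight is at most $t$, then
\begin{equation}\label{eq:width}
 \sum_{l>k}\tr(J^*P_lJ)\le t\,2^{-k}.
\end{equation}
This bound on the effective dimension of the cells above level $k$ does not involve $\dim\Hc$. In this respect it resembles the dimension-independent width estimates in \cite{BNS}.

Throughout, $R$ is a fixed bound for the norms of all gradings that occur. The indices $k$ and $h$ are kept in registers of dimension $O(R)$. Matrices indexed by all integers are restricted to these registers, which discards only vanishing components. By Lemma~\ref{lem:calculus}(ii), an explicit contraction acting on a bounded number of such registers and of registers for the index $j$ has a block encoding of size at most $s_0=(rR)^{O(1)}$. The \emph{size} of a graded encoding is the maximum of $s_0$ and the sizes of its three circuits.

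The summation over $h$ in \eqref{eq:E} makes
\begin{equation}\label{eq:commute}
 E^*E=\sum_{j,h}w_h^2\,2^{-G}(\tilde\rho_j)_h^*(\tilde\rho_j)_h\,2^{-G}
\end{equation}
commute with $G$. The next estimate shows that if the weight is large, most of it lies where $|E|$ is small.

\begin{lemma}\label{lem:mass}
For a graded encoding of weight at most $t$, where $t\ge2$,
\[
 \tr\bigl(J^*2^G|E|J\bigr)\le Cr\log^2t.
\]
\end{lemma}

\begin{proof}
Let $Q=JJ^*$ and $t_k=2^k\tr(P_kQ)$, so that $\sum_kt_k\le t$. By \eqref{eq:commute}, we have $2^G|E|=\sum_l|X_l|$ with
\[
 X_l=2^lEP_l=\sum_{j,k}w_{k-l}\,\ket j\ket{k-l}\otimes P_k\tilde\rho_jP_l.
\]
The polar decomposition gives $|X_l|=U_l^*X_l$ for a contraction $U_l=U_lP_l$. Hence
\begin{equation}\label{eq:mass1}
\begin{aligned}
 \tr(Q|X_l|)&=\tr(P_lQP_l\,U_l^*X_l)\\
 &\le\sum_{j,k}w_{k-l}\min\bigl\{\|P_k\tilde\rho_jP_l\|_1,\ \|P_lQP_l\|_2\,\|P_k\tilde\rho_jP_l\|_2\bigr\}.
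\end{aligned}
\end{equation}
We sum over $l$ with $j$ and $h=k-l$ fixed. By \eqref{eq:component}, the first entries of the minimum add up to at most one.

For the second entries, note that $\|P_lQP_l\|_2\le\|P_lQ\|_2=(2^{-l}t_l)^{1/2}$. From $\|X_l\|\le2^l$ and $w_h\ge1$ we get $\|\tilde\rho_jP_l\|\le2^l$. As $\tilde\rho_j=Q\tilde\rho_j$, it follows that
\[
 \|P_k\tilde\rho_jP_l\|_2\le\|P_kQ\|_2\,\|\tilde\rho_jP_l\|\le(2^{-k}t_k)^{1/2}\,2^l.
\]
Because $\tilde\rho_j$ is Hermitian, the same norm is also at most $(2^{-l}t_l)^{1/2}2^k$. The second entry is therefore at most $(t_{l+h}t_l)^{1/2}2^{-h/2}$ for $h\ge0$, and at most $t_l2^{-|h|}$ for $h<0$. In both cases, the sum over $l$ is at most $t2^{-|h|/2}$. Thus \eqref{eq:mass1} yields
\[
 \tr(Q\,2^G|E|)\le r\sum_h(1+|h|)\min\{1,t2^{-|h|/2}\}.
\]
The terms with $|h|\le2\log t$ contribute $O(r\log^2t)$, and the others $O(r\log t)$.
\end{proof}

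\subsection{Recursive construction}

\subsubsection{Bilinear combinations}

\begin{lemma}\label{lem:product}
Let $(\rho'_a)$ and $(\rho''_b)$ have graded encodings with gradings $G',G''$, weights $t',t''$ and size at most $s$. Let $\rho_j=\sum_{a,b}c_{jab}\,\rho'_a\otimes\rho''_b$, where $c_{jab}\in[-1,1]$ and $\|\rho_j\|_1\le1$. Then $(\rho_j)$ has a graded encoding of weight at most $8r^{3/2}t't''$ and size $O(s)$, with $\|G\|\le\|G'\|+\|G''\|+O(\log2r)$.
\end{lemma}

\begin{proof}
Let $g$ be the least integer with $2^g\ge4r^{3/2}$, and set
\[
 J=J'\otimes J'',\qquad G=G'\otimes\one+\one\otimes G''+g.
\]
The weight is $2^gt't''$. To obtain $\Gamma$, apply $\Gamma'\otimes\Gamma''$, compute $k'+k''+g$ into a new register, and apply $(\Gamma'\otimes\Gamma'')^*$.

Components multiply by the rule $(X'\otimes X'')_h=\sum_{h'+h''=h}X'_{h'}\otimes X''_{h''}$. Up to the order of the registers, we thus have
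\[
 E=2^{-g}(c\otimes\mathsf C\otimes\one)(E'\otimes E''),\qquad
 \mathsf C\ket{h'}\ket{h''}=\frac{w_{h'+h''}}{w_{h'}w_{h''}}\ket{h'+h''},
\]
where $c$ is the $r\times r^2$ matrix of coefficients. Its norm is at most $r^{3/2}$. The matrix $\mathsf C\mathsf C^*$ is diagonal, and since $w_{h'+h''}\le w_{h'}+w_{h''}$, its entries are at most
\[
 \sum_{h'+h''=h}\bigl(w_{h'}^{-1}+w_{h''}^{-1}\bigr)^2\le4\sum_{h'}w_{h'}^{-2}<16.
\]
So $2^{-g}c\otimes\mathsf C$ is an explicit contraction, and Lemma~\ref{lem:calculus}(i) applies.
\end{proof}

\subsubsection{Exact reduction of the weight}

We now split every cell in two by a coherent test of whether $|E|$ is small. On the part that passes the test, the grading is lowered and $E$ is amplified accordingly. The test is chosen so that the amplified operator is precisely a Chebyshev polynomial of $E$. Alternating a test with a partial amplification is an idea familiar from search with bounded-error inputs \cite{HMW} and from variable-time amplitude amplification \cite{Ambainis}.

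\begin{lemma}\label{lem:reduce}
There is an absolute constant $C_0$ such that the following holds for $t\ge t_0:=(C_0r)^{20}$. A graded encoding of weight at most $t$ and size $s$ can be converted into a graded encoding of the same tuple of weight at most $t^{3/5}$ and size at most $t^2s$. The norm of the grading increases by $O(\log t)$.
\end{lemma}

\begin{proof}
Let $\mu=\lceil\frac12\log t\rceil$ and $m=2^\mu+1$, so that $m$ is odd and $m\le3\sqrt t$. Define an even polynomial $v$ by
\[
 v(\sin\theta)=\frac{\sin m\theta}{m\sin\theta}=\frac1m\sum_{|i|\le(m-1)/2}\cos2i\theta.
\]
Equivalently,
\begin{equation}\label{eq:v}
 v(y)=\frac1m\sum_{|i|\le(m-1)/2}(-1)^i\Ch_{2|i|}(y),\qquad m\,y\,v(y)=(-1)^{(m-1)/2}\Ch_m(y).
\end{equation}
For $y\in[0,1]$, we have $|v(y)|\le1$. From $1-\cos2i\theta\le2i^2\sin^2\theta$ we get $1-v(y)\le m^2y^2/6$, and therefore
\begin{equation}\label{eq:vbound}
 1-v(y)^2\le\min\{1,m^2y^2\}\le my.
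\end{equation}
By \eqref{eq:v} and Lemma~\ref{lem:calculus}, both $v(|E|)$ and $m\,E\,v(|E|)$ have block encodings of size $O(m^3s)$. Let $U$ be the one for $v(|E|)$.

We define the new space as the tensor product of a register for $k$, the ancilla register of $U$, and $\Kc$. The map
\[
 V=\sum_k\ket k\otimes U(\ket0\otimes P_k)
\]
is an isometry from $\Kc$ into this space, and it is the composition of $\Gamma$ and $U$. Let $\hat G$ be the observable that reads $k$ from the first register, with value zero on basis states outside the known range of $G$. Then $\hat GV=VG$. Let $\Pi_0$ be the projection onto the state $\ket0$ of the ancilla register, and $\Pi_1=\one-\Pi_0$. Both commute with $\hat G$. Since $v(|E|)$ commutes with every $P_k$ by \eqref{eq:commute},
\begin{equation}\label{eq:branch}
 \Pi_0V=(\ket0\otimes\Gamma)\,v(|E|),\qquad V^*\Pi_0V=v(|E|)^2,
\end{equation}
where $\ket0$ refers to the ancilla register.

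With $e_0=-\mu$, $e_1=0$, and $g$ the least integer such that $2^g\ge4(1+\mu)$, set
\[
 J^+=VJ,\qquad G^+=\hat G+g+e_0\Pi_0+e_1\Pi_1.
\]
The grading $G^+$ is diagonal in the computational basis, and the associated operator $\Gamma^+$ has a block encoding of size $O(m^3s)$, as does $J^+$.

We next determine $E^+$. For $a,b\in\{0,1\}$, the operator $\Pi_aV(\tilde\rho_j)_hV^*\Pi_b$ shifts $G^+$ by $h+e_a-e_b$. Moreover, $V^*\Pi_b2^{-G^+}=2^{-g-e_b}2^{-G}V^*\Pi_b$. Inserting this into \eqref{eq:E} gives
\begin{equation}\label{eq:Eplus}
 E^+=2^{-g}\sum_{a,b\in\{0,1\}}\bigl(\one\otimes\mathsf S_{e_a-e_b}\otimes\Pi_aV\bigr)\,Y_b,
\end{equation}
where
\[
 \mathsf S_e\ket h=\frac{w_{h+e}}{w_h}\ket{h+e},\qquad Y_b=2^{-e_b}EV^*\Pi_b.
\]
The operator $Y_1$ is a product of block-encoded operators. So is $Y_0$, because by \eqref{eq:branch},
\[
 Y_0=\frac{2^\mu}{m}\,\bigl(m\,E\,v(|E|)\bigr)(\ket0\otimes\Gamma)^*,\qquad 2^\mu<m.
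\]
Also $\|\mathsf S_e\|\le1+|e|\le1+\mu$. Thus \eqref{eq:Eplus} is a combination of four block-encoded operators with coefficients $2^{-g}(1+\mu)\le1/4$. It has a block encoding of size $O(m^3s)=O(t^{3/2}s)$.

Finally, by \eqref{eq:branch}, \eqref{eq:vbound} and Lemma~\ref{lem:mass}, the new weight is
\[
\begin{aligned}
 2^g\tr\Bigl(J^*2^G\bigl(2^{-\mu}v(|E|)^2+\one-v(|E|)^2\bigr)J\Bigr)
 &\le2^g\Bigl(2^{-\mu}t+m\tr\bigl(J^*2^G|E|J\bigr)\Bigr)\\
 &\le Cr\sqrt t\,\log^3t.
\end{aligned}
\]
As $\log^3t=O(t^{1/20})$, a sufficiently large $C_0$ makes this at most $t^{3/5}$, and the size at most $t^2s$, for all $t\ge t_0$.
\end{proof}

\begin{proposition}\label{prop:encoding}
For a normalized network of rank $r$ and depth $L$, the tuple at the root has a graded encoding of weight at most $t_0$ and size at most $(2r)^{O(L)}n^{O(1)}$.
\end{proposition}

\begin{proof}
We construct an encoding of weight at most $t_0$ at every node. At a leaf, take $J=\one$ and $G=g\one$ with $\sqrt r\le2^g<2\sqrt r$. Then $E$ is an explicit contraction, and the weight is at most $2\sqrt r\,n$. Let $i_0\ge0$ be minimal with $t_*:=t_0^{(5/3)^{i_0}}\ge2\sqrt r\,n$, and apply Lemma~\ref{lem:reduce} with $t=t_0^{(5/3)^i}$ for $i=i_0,\dots,1$. The weight drops to at most $t_0$, and the size is multiplied by at most $t_*^5=(2rn)^{O(1)}$. The resulting grading has norm $O(\log2rn)$.

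At an interior node, Lemma~\ref{lem:product} gives weight at most $8r^{3/2}t_0^2\le t_0^{5/2}$. Two applications of Lemma~\ref{lem:reduce} lower this to $t_0^{3/2}$ and then to $t_0^{9/10}$. The size is at most $Ct_0^8$ times the larger of the sizes at the children. The norm of the grading exceeds the sum of the norms at the children by $O(\log2r)$.

Hence $R=O(d\log2rn)$ is an admissible bound, and the size at the root is at most $(Ct_0^8)^L(2rnd)^{O(1)}$. Since $d\le2^L$, this is the claim.
\end{proof}

\subsection{Approximation of the Helstrom measurement}

Write $\Delta=\rho_1$. The maximum of $\tr(M\Delta)$ over Hermitian contractions $M$ is $\|\Delta\|_1$, and it is attained at $\sgn\Delta$. We approximate this operator one scale at a time, using the odd function
\[
 f(y)=\frac{y}{(1+y^2)^2}.
\]

\begin{lemma}\label{lem:scale}
Consider a graded encoding of size $s$ and weight at most $t$, where $t\ge1$. Let $\lambda=2^{-i}$ with $i\ge0$ an integer, and let $\xi\in(0,1)$. There is a Hermitian operator $\Phi_\lambda$ with
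\[
 \bigl\|\bigl(\Phi_\lambda-f(\Delta/\lambda)\bigr)|\Delta|^{1/2}\bigr\|_2\le\xi,
\]
such that $\Phi_\lambda/4$ has a block encoding of size polynomial in $s$, $t$, $1/\xi$ and $\log\dim\Hc$.
\end{lemma}

\begin{proof}
Choose a power of two $\Lambda\in[2t/\xi^2,4t/\xi^2]$, and define $k$ by $2^k=\Lambda\lambda$. Let $P=\sum_{l\le k}P_l$ and $Z=J^*PJ$. Then $0\le Z\le\one$, and $\tr(\one-Z)\le t2^{-k}$ by \eqref{eq:width}.

A function of $G$ with values in $[0,1]$ is of the form $\Gamma^*(D\otimes\one)\Gamma$ with a diagonal contraction $D$. The operator $\frac12\tilde\rho_12^{-G}$ is obtained from $E$ by applying the row vector $\frac12\bra1\otimes\sum_hw_h^{-1}\bra h$, whose norm is less than one. Hence $Z$ and
\[
 2^{-k-1}\Delta Z=J^*\bigl(\tfrac12\tilde\rho_12^{-G}\bigr)\bigl(2^{G-k}P\bigr)J
\]
have block encodings of size $O(s)$. With $X=\Delta/\lambda$, the same is then true of
\[
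 Y=\frac1{4\Lambda}\bigl(\ket0\otimes Z+\ket1\otimes XZ\bigr)
  =\frac1{4\Lambda}\ket0\otimes Z+\frac12\ket1\otimes2^{-k-1}\Delta Z.
\]

The range of $Y$ lies in the graph of $X$. More precisely, set $K=(\one+X^2)^{-1/2}$. Then $Y=VY_0$, where $V=\ket0\otimes K+\ket1\otimes XK$ is an isometry and $Y_0=K^{-1}Z/(4\Lambda)$. For $q=\lceil64\Lambda^2\ln(\xi^{-2}\dim\Hc)\rceil$, let
\[
 B=\one-(\one-YY^*)^q=V\Theta V^*,\qquad\Theta=\one-(\one-Y_0Y_0^*)^q.
\]
Since $\one-YY^*=\frac12(\one-\Ch_2(|Y^*|))$, the operator $B/2$ has a block encoding of size $O(q^2s)$. Its blocks with respect to the first qubit give
\[
 \Phi_\lambda:=B_{01}B_{00}=K\,\Theta\,(XK^2)\,\Theta\,K,
\]
which is Hermitian, and $\Phi_\lambda/4$ has a block encoding of size $O(q^2s)$.

If $\Theta$ is replaced by $\one$, the last expression becomes $XK^4=f(X)$. We have $0\le\Theta\le\one$, $\|K\|\le1$, $\|XK^2\|\le1/2$ and $\|K|\Delta|^{1/2}\|^2\le\lambda/2$. Consequently,
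\begin{equation}\label{eq:scaleerr}
 \bigl\|(\Phi_\lambda-f(X))|\Delta|^{1/2}\bigr\|_2^2\le\frac\lambda2\|\one-\Theta\|_2^2\le\frac\lambda2\tr(\one-\Theta).
\end{equation}
The square matrix $Y_0Y_0^*$ has the same eigenvalues as $Y_0^*Y_0$, and $Y_0^*Y_0\ge Z^2/(16\Lambda^2)$. For $z\in[0,1]$, distinguishing $z\le1/2$ from $z>1/2$ shows that
\[
 \bigl(1-z^2/(16\Lambda^2)\bigr)^q\le2(1-z)+e^{-q/(64\Lambda^2)}.
\]
By monotonicity of eigenvalues, $\tr(\one-\Theta)\le2t2^{-k}+\xi^2$. The right side of \eqref{eq:scaleerr} is thus at most $t/\Lambda+\xi^2/2\le\xi^2$.
\end{proof}

\begin{theorem}\label{thm:helstrom}
Let $\Delta$ be represented by a normalized network of rank $r$, depth $L$ and local dimension $n$, and let $0<\eps<1$. There is a circuit of size
\[
 (2r)^{O(L)}(n/\eps)^{O(1)}
\]
that measures an operator $M$ with $\tr(M\Delta)\ge\|\Delta\|_1-\eps$. It can be computed in time polynomial in this bound and in the length of the description of the network.

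In particular, if $\Delta=(\varrho_0-\varrho_1)/2$ for two equally likely states, the circuit identifies the state with probability at least $\frac12+\frac14\|\varrho_0-\varrho_1\|_1-\frac\eps2$, which is within $\eps/2$ of the optimum over all measurements.
\end{theorem}

\begin{proof}
Take the encoding of Proposition~\ref{prop:encoding}, and set
\[
 q=\lceil\log(8n^d/\eps)\rceil,\qquad\kappa=\frac1{32q},\qquad\xi^2=\frac{\eps\kappa^2}4.
\]
With the operators of Lemma~\ref{lem:scale}, define
\[
 \Phi=\frac1{4q}\sum_{i=0}^{q-1}\Phi_{2^{-i}},\qquad\varphi(y)=\frac1{4q}\sum_{i=0}^{q-1}f(2^iy).
\]
Then $\Phi$ is Hermitian, it has a block encoding of the required size, and $\|(\Phi-\varphi(\Delta))|\Delta|^{1/2}\|_2\le\xi$. Since $f$ preserves signs and $f\ge1/4$ on $[1/2,1]$, we have $\sgn(y)\varphi(y)\ge2\kappa$ for $2^{-q}\le|y|\le1$. Let $M=\vartheta(\Phi)$ be given by Lemma~\ref{lem:calculus}(iv) with $\eta=\eps/4$.

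Let $(\psi_j)$ be an orthonormal eigenbasis of $\Delta$ with eigenvalues $y_j$, and put $\zeta_j=\|(\Phi-\varphi(y_j))\psi_j\|$. Then $\sum_j|y_j|\zeta_j^2\le\xi^2$. By Chebyshev's inequality, the spectral measure of $\Phi$ in $\psi_j$ has mass at most $\zeta_j^2/\kappa^2$ at distance more than $\kappa$ from $\varphi(y_j)$. For $|y_j|\ge2^{-q}$, this implies
\[
 \sgn(y_j)\langle\psi_j,M\psi_j\rangle\ge1-\eta-2\zeta_j^2/\kappa^2.
\]
The absolute values of the remaining eigenvalues add up to at most $n^d2^{-q}\le\eps/8$. Multiplying by $|y_j|$ and summing, we find
\[
 \tr(M\Delta)\ge\|\Delta\|_1-\eta-2\xi^2/\kappa^2-\eps/4=\|\Delta\|_1-\eps.
\]
For two states, guessing $\varrho_0$ on the output $+1$ succeeds with probability $\frac12+\frac12\tr(M\Delta)$, and the optimal value is $\frac12+\frac12\|\Delta\|_1$.
\end{proof}

\begin{remark}
For bounded rank and a balanced tree, the size is polynomial in $d$, $n$ and $1/\eps$. This covers two arbitrary product states (Example~\ref{ex:product}) and two hidden Markov sources with a bounded number of hidden states (Example~\ref{ex:hmm}). Since these states can be prepared efficiently, repeating the measurement also estimates their trace distance to additive error $\eps$ in quantum polynomial time.
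\end{remark}

\section{Decoding of polar codes}\label{sec:polar}

We now fix a channel $x\mapsto\sigma_x$ with $A$ input letters, whose outputs are density matrices on $\mathbb C^n$ with rational real and imaginary parts. Running times are understood to be polynomial also in the length of these data. The fidelity is $F(\varrho,\varrho')=\|\varrho^{1/2}\varrho'^{1/2}\|_1$. We use the inequalities of Fuchs and van de Graaf \cite{FvdG},
\begin{equation}\label{eq:fvdg}
 1-F(\varrho,\varrho')\le\tfrac12\|\varrho-\varrho'\|_1\le\sqrt{1-F(\varrho,\varrho')^2}.
\end{equation}

\subsection{Polar codes as tree tensor networks}

For $N=2^L$, the polar transform $\Enc_N$ of \cite{Arikan} is the bijection of $\{0,1\}^N$ defined by $\Enc_1(u)=u$ and
\[
 \Enc_N(u)=\bigl(\Enc_{N/2}(u'),\Enc_{N/2}(u'')\bigr),\qquad u'_i=u_{2i-1}\oplus u_{2i},\quad u''_i=u_{2i}.
\]
General alphabets and input distributions are handled by the usual combination of a many-to-one labeling \cite{Gallager} and multilevel coding \cite{IH}. Fix a map $\phi\colon\{0,1\}^b\to\{1,\dots,A\}$. For $u=(u^1,\dots,u^b)\in\{0,1\}^{bN}$, put $z^\ell=\Enc_N(u^\ell)$ and send the letters $\phi(z^1_\nu,\dots,z^b_\nu)$, $\nu=1,\dots,N$. The receiver obtains
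\[
 \sigma(u)=\bigotimes_{\nu=1}^N\sigma_{\phi(z^1_\nu,\dots,z^b_\nu)}.
\]
We number the bits of $u$ from $1$ to $bN$, with those of $u^1$ first. A \emph{polar code} is specified by a set $\Ic\subset\{1,\dots,bN\}$ of positions that carry the message, and by \emph{frozen values} for the other bits, which are known to the receiver. Its rate is $\#\Ic/N$. Error probabilities refer to a uniformly distributed message. The codes of \cite{WG} are the case where $A=2$, $b=1$ and $\phi$ is a bijection.

For a bit string $y$, let $\varrho_y$ be the mean of $\sigma(u)$ over all $u$ that begin with $y$. The reliability of bit $i$ is measured by
\[
 F_i=2^{-(i-1)}\sum_{y\in\{0,1\}^{i-1}}F(\varrho_{y0},\varrho_{y1}).
\]

\begin{lemma}\label{lem:rank2}
Let $N\ge2$. For each string $y$ of length less than $bN$, the operator $(\varrho_{y0}-\varrho_{y1})/2$ is represented by a normalized network of rank two and depth $L$. The network can be computed in time polynomial in $N$, $2^b$ and $n$.
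\end{lemma}

\begin{proof}
Suppose that the bit following $y$ belongs to $u^\ell$. Then $y$ determines $z^1,\dots,z^{\ell-1}$, while the bits of $z^{\ell+1},\dots,z^b$ are independent and uniform. Averaging over the latter leaves at each position $\nu$ a pair of states indexed by $z^\ell_\nu$. It therefore suffices to treat $b=1$, with states that may depend on the position.

Denote by $\varrho'$ and $\varrho''$ the corresponding means for the two halves of the positions. Write $u_{\le i}$ and $u_{<i}$ for the initial segments of $u$. The definition of $\Enc_N$ gives
\begin{equation}\label{eq:polarrec}
 \varrho_{u_{\le2i}}=\varrho'_{u'_{\le i}}\otimes\varrho''_{u''_{\le i}},\qquad
 \varrho_{u_{\le2i-1}}=\frac12\sum_{u_{2i}\in\{0,1\}}\varrho'_{u'_{\le i}}\otimes\varrho''_{u''_{\le i}}.
\end{equation}
If $y$ has length $2i-2$ or $2i-1$, it determines $y'=u'_{<i}$ and $y''=u''_{<i}$. By \eqref{eq:polarrec}, the pair $(\varrho_{y0},\varrho_{y1})$ arises from $(\varrho'_{y'0},\varrho'_{y'1})$ and $(\varrho''_{y''0},\varrho''_{y''1})$ as in \eqref{eq:network}, with coefficients in $\{0,\frac12,1\}$. Recursion assigns one pair of states to every node of the balanced tree. At the root, we replace the first row of coefficients by half the difference of the two rows.
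\end{proof}

Fix $\eta\in(0,1)$. For each $y$, Theorem~\ref{thm:helstrom} and Lemma~\ref{lem:rank2} provide a test between $\varrho_{y0}$ and $\varrho_{y1}$ whose error probability exceeds the optimal one by at most $\eta$. It is computed from $y$, and carried out, in time polynomial in $N$, $2^b$, $n$ and $1/\eta$. Let $\pi_i$ be its error probability averaged over $y\in\{0,1\}^{i-1}$. By \eqref{eq:fvdg},
\begin{equation}\label{eq:pi}
 \pi_i\le F_i/2+\eta.
\end{equation}

\begin{proposition}\label{prop:decoder}
Every polar code has a quantum decoder that runs in time polynomial in $N$, $2^b$, $n$ and $1/\eta$, and whose error probability, averaged over the frozen values, is at most
\[
 4\sum_{i\in\Ic}\pi_i\le2\sum_{i\in\Ic}F_i+4bN\eta.
\]
\end{proposition}

\begin{proof}
We follow the successive cancellation scheme of \cite{WG}. The bits are determined in increasing order, and frozen bits are filled in. For $i\in\Ic$, the decoder computes the test belonging to the string $y$ found so far. It runs this circuit with fresh ancillas, measures the output qubit, and runs the circuit backwards. This is a projective measurement on the received system and the ancillas.

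For fixed $u$, let $\Pi_i(u)$ be the projection for the outcome $u_i$ in the test belonging to $u_{<i}$, and let $\hat\sigma(u)$ be $\sigma(u)$ together with all ancillas in their initial state. Decoding is correct precisely when the projections $\Pi_i(u)$, $i\in\Ic$, are passed in succession. Gao's union bound \cite{Gao} states that the probability of failing at least one of a sequence of projective tests is at most four times the sum of their failure probabilities on the initial state. The error probability is thus at most $4\sum_{i\in\Ic}\tr((\one-\Pi_i(u))\hat\sigma(u))$. Since $\Pi_i(u)$ depends only on $u_{\le i}$, the mean of the $i$th trace over $u$ is $\pi_i$. The last inequality follows from \eqref{eq:pi}.
\end{proof}

\subsection{Speed of polarization}

For a channel $W=(\sigma_0,\sigma_1)$ with binary input, let $I(W)$ be the quantity \eqref{eq:chi} for uniform $p$, and let
\[
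 F(W)=F(\sigma_0,\sigma_1),\qquad\tau(W)=\tfrac12\|\sigma_0-\sigma_1\|_1.
\]
One step of the polar transform produces the channels
\[
 W^-\colon u\mapsto\frac12\sum_v\sigma_{u\oplus v}\otimes\sigma_v,\qquad
 W^+\colon v\mapsto\frac12\sum_u\ket u\bra u\otimes\sigma_{u\oplus v}\otimes\sigma_v.
\]
We abbreviate $F=F(W)$, $F^\pm=F(W^\pm)$, and likewise for $I$ and $\tau$. The following relations are proved in \cite{WG}, where the fidelity is the square of ours:
\begin{equation}\label{eq:WG}
 I^-+I^+=2I,\qquad F^+=F^2,\qquad F^-\le F(2-F),\qquad I\le\sqrt{1-F^2}.
\end{equation}
The two outputs of $W^-$ differ by $\frac12(\sigma_0-\sigma_1)^{\otimes2}$. Together with the triangle inequality for $W^+$, this gives
\begin{equation}\label{eq:tau}
 \tau^-=\tau^2,\qquad\tau^+\le\min\{1,2\tau\}.
\end{equation}
Let $W_0=W$, and obtain $W_{m+1}$ from $W_m$ by applying $+$ or $-$ with equal probability, independently at each step. The proof of the next lemma has the two stages known from the classical case \cite{AT,GX,HAU}, with $F\tau$ as the potential.

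\begin{lemma}\label{lem:speed}
There are absolute constants $\gamma>0$ and $N_0$ such that for every $W$ and every $N=2^L\ge N_0$,
\[
 \mathbb P\bigl(F(W_L)\le2^{-N^\gamma}\bigr)\ge I(W)-N^{-\gamma}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:WG} and \eqref{eq:tau}, we have $F^+\tau^+\le xF\tau$ and $F^-\tau^-\le yF\tau$, where
\[
 x=F\min\{2,1/\tau\}\le2,\qquad y=\tau(2-F)\le2,\qquad xy=F(2-F)\min\{2\tau,1\}.
\]
If $\tau\le0.45$, then $xy\le0.9$. Otherwise $F\le0.9$ by \eqref{eq:fvdg}, and $xy\le0.99$. For $a>0$, convexity in $\ln x$ shows that under the constraints $x,y\le2$ and $xy\le0.99$,
\[
 \tfrac12(x^a+y^a)\le\theta(a):=\tfrac12(2^a+0.495^a).
\]
Since $\theta(0)=1$ and $\theta'(0)=\frac12\ln0.99<0$, we can fix $a>0$ with $\theta=\theta(a)<1$. It follows that $\mathbb E\,(F(W_m)\tau(W_m))^a\le\theta^m$. By Markov's inequality, there is an absolute $c\in(0,1)$ such that
\[
 \mathbb P\bigl(\min\{F(W_m),\tau(W_m)\}>2^{-2cm}\bigr)\le2^{-cm}.
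\]
From \eqref{eq:fvdg} and \eqref{eq:WG} we obtain $I\le\sqrt{2\tau}$. Since also $I\le1$ and $\mathbb E\,I(W_m)=I(W)$,
\begin{equation}\label{eq:stage1}
 \mathbb P\bigl(F(W_m)\le2^{-2cm}\bigr)\ge I(W)-3\cdot2^{-cm}.
\end{equation}

Now take $k=\lfloor cL/2\rfloor$ and $m=L-k\ge L/2$. On the event in \eqref{eq:stage1}, we have $-\log F(W_m)\ge cL$. A plus step doubles $-\log F$, and a minus step lowers it by at most one. By induction, after $i\le k$ further steps of which $j$ are plus steps, it is at least $2^j(cL-i)$. By Hoeffding's inequality, at least $k/4$ of the last $k$ steps are plus steps, except with probability $e^{-k/8}$. Hence
\[
 \mathbb P\bigl(-\log F(W_L)\ge2^{k/4}cL/2\bigr)\ge I(W)-3\cdot2^{-cL/2}-e^{-k/8},
\]
which implies the statement for small $\gamma$ and large $N_0$.
\end{proof}

\subsection{Complexity of approaching capacity}

Combining the decoder with the last estimate gives our main result on coding.

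\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $x\mapsto\sigma_x$ be a classical-quantum channel with $A$ inputs and output dimension $n$, let $p$ be a rational input distribution, and let $\delta,\eps\in(0,1/2)$. For every power of two
\[
 N\ge\bigl(\delta^{-1}\log(An/\eps)\bigr)^C,
\]
there is a polar code of length $N$ and rate at least $\chi(p)-\delta$ such that:
\begin{enumerate}[{\rm(i)}]
\item a message is encoded with $O(N\log N\,\log(An/\delta))$ bit operations and $N$ evaluations of $\phi$;
\item a quantum algorithm decodes it with error probability at most $\eps$, in time polynomial in $N$, $A$, $n$ and $1/\eps$;
\item a quantum algorithm with running time polynomial in the same parameters finds such a code with probability at least $1-\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
For any $b$, rounding $p$ gives a map $\phi$ under which the uniform distribution on $\{0,1\}^b$ has an image $\hat p$ with $\|p-\hat p\|_1\le A2^{-b}$. By Fannes' continuity bound for the entropy \cite[Theorem 11.6]{NC}, some $b=O(\log(An/\delta))$ ensures that $\chi(\hat p)\ge\chi(p)-\delta/2$. In particular, $2^b$ is polynomial in $A$, $n$ and $N$. The bound in (i) follows from the recursion defining $\Enc_N$.

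For $\ell=1,\dots,b$, let $W^{(\ell)}$ be the channel with input $z_\ell$ whose output consists of $\sigma_{\phi(z_1,\dots,z_b)}$ and a classical copy of $z_1,\dots,z_{\ell-1}$, the bits other than $z_\ell$ being independent and uniform. By the chain rule, $\sum_\ell I(W^{(\ell)})=\chi(\hat p)$.

Consider the channel that maps a bit of $u^\ell$ to the received state together with a classical copy of all earlier bits of $u$. If this bit has number $i$, the fidelity of the channel is $F_i$. The strings $u^1,\dots,u^{\ell-1}$ are in bijection with $z^1,\dots,z^{\ell-1}$. By \eqref{eq:polarrec}, the $N$ channels obtained in this way from $u^\ell$ are therefore, up to relabeling classical registers, the $N$ channels obtained from $W^{(\ell)}$ by $L$ plus or minus steps.

Set $\eta=\eps^2/(32bN)$. If $C$ is large enough, then $N\ge N_0$, $bN^{-\gamma}\le\delta/2$ and $2^{-N^\gamma}\le2\eta$. Lemma~\ref{lem:speed} now gives
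\begin{equation}\label{eq:count}
 \#\{i:F_i\le2\eta\}\ge N\bigl(\chi(\hat p)-bN^{-\gamma}\bigr)\ge N(\chi(p)-\delta).
\end{equation}

To select the information set, we estimate the numbers $\pi_i$ by simulation. In one trial, we draw $u$ uniformly, prepare the product state $\sigma(u)$, and apply the test belonging to $u_{<i}$. With $O(\eta^{-2}\log(bN/\eps))$ trials for each $i$, all estimates $\hat\pi_i$ are within $\eta$ of $\pi_i$, except with probability $\eps/2$. Suppose that this is the case, and let
\[
 \Ic=\{i:\hat\pi_i\le3\eta\}.
\]
By \eqref{eq:pi}, this set contains all indices counted in \eqref{eq:count}, so the rate is as claimed. Each $i\in\Ic$ satisfies $\pi_i\le4\eta$. By Proposition~\ref{prop:decoder}, the error probability averaged over the frozen values is at most $16bN\eta=\eps^2/2$. For uniformly drawn frozen values, it is thus at most $\eps$, except with probability $\eps/2$. This proves (ii) and (iii), and with them the existence of the code.
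\end{proof}

\begin{remark}
We close with some comments on the scope of the result.
\begin{enumerate}[{\rm(i)}]
\item For a fixed channel and a fixed error probability, taking $p$ nearly optimal gives codes within $\delta$ of the Holevo capacity for which the block length and all running times are polynomial in $1/\delta$. The degree of the polynomial does not depend on the channel.
\item If the $\sigma_x$ are the outputs of a finite-dimensional quantum channel on a finite ensemble of inputs, the theorem attains the Holevo information of that ensemble. Entangled inputs over a fixed number of channel uses are covered by treating these uses as one letter.
\item The exponents that come out of Lemmas~\ref{lem:reduce} and~\ref{lem:speed} are large, and we have not tried to optimize them. We do not obtain the decoding time $O(N\log N)$ of classical polar codes. Our running time is also polynomial in $1/\eps$ rather than in $\log(1/\eps)$, and the construction in (iii) uses a quantum computer.
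\item The depth enters Theorem~\ref{thm:helstrom} through the factor $(2r)^{O(L)}$, as it enters the estimates of \cite{BNS} through $B^{O(L)}$. On balanced trees, the bound is polynomial for bounded rank and quasi-polynomial for polynomial rank. Whether it can be made polynomial in the rank remains open.
\end{enumerate}
\end{remark}

\end{document}
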